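\documentclass[oneside,reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ass}[thm]{Assumption}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathcal F}
\newcommand{\K}{\mathbb K}
\newcommand{\dd}{\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\bmo}{\mathrm{bmo}}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator*{\osc}{osc}

\begin{document}

\title[Radner equilibrium without the Markov property]{Radner equilibrium and systems of quadratic BSDEs without the Markov property}
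\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Radner equilibrium, incomplete market, quadratic BSDE system, Baire category, nonuniqueness}

\begin{abstract}
We solve every system of quadratic BSDEs that has a bounded terminal value and satisfies the a priori boundedness condition. No Markov structure, smallness or regularity is required; where the generator is discontinuous, the equation is read as an inclusion. We apply this to CARA economies with several stocks and arbitrary bounded path-dependent data. An equilibrium with nondegenerate endogenous volatility exists after an arbitrarily small uniform perturbation of the data, and a generic economy has exactly one equilibrium. For one stock and Markovian data, existence needs neither a perturbation nor any smoothness of the payoffs. Uniqueness can fail: we construct a smooth economy with a continuum of equilibria.
\end{abstract}

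\maketitle

\section{Introduction}

\noindent{\bf The equilibrium problem.} The volatility of equilibrium prices decides which risks can be traded, and demand jumps when its rank drops. In discrete time this is behind Hart's example of nonexistence \cite{Hart}, and it is the reason why the theorems of Duffie and Shafer \cite{DS} hold only for generic economies.

For incomplete markets in continuous time, the strongest result we know with an endogenous stock volatility is that of Escauriaza, Schwarz and Xing \cite[Theorem 3.4]{ESX}. They obtain an equilibrium with nondegenerate volatility for CARA agents and one stock. The dividend and endowments must have the form $g(X_1)$, where $g\in C^2\cap W^2_2\cap W^2_\infty$ and $X$ is a uniformly elliptic diffusion whose coefficients have H\"older continuous spatial derivatives. Uniqueness and the case of several stocks are left open there \cite[Remark 3.5 and \S9]{ESX}. Even with a prescribed volatility, the general existence results assume Markovian data \cite{XZ} or a smallness condition \cite{KXZ}.

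\medskip

\noindent{\bf Backward stochastic differential equations.} The obstacle is the solvability of quadratic BSDE systems, a problem raised by Peng \cite{Peng}. Solutions need not exist \cite{FdR}. They are known to exist for small data \cite{Tev}, in Markovian settings \cite{XZ}, and for generators with diagonal, triangular or related structure \cite{HT,JZ,Jac,FHT}. Wang \cite{Wang} recently obtained universal existence and generic uniqueness for the systems of a particular two-player game.

Strong existence is a difficulty even for bounded continuous generators. It is known for Markovian data \cite{HLP} and for data depending on finitely many dates \cite{HM}. Compactness methods give weak solutions \cite{BR}. If the generator depends on the whole path of the solution, there may be no strong one \cite{BE}.

\medskip

\noindent{\bf Selection in place of compactness.} Without the Markov property, approximate solutions are not compact in $L^2$. However, they can be pasted together on events known at a given time, and they can be extended backward in time. We show that these two properties alone produce a sequence that converges in $L^2$ at all rational times. The proof takes a minimal family of weak limits and applies Baire's theorem to it. It borrows random subsequences from \cite{KS}, and is in the spirit of the category method for differential inclusions \cite{Cel}.

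\medskip

\noindent{\bf Our contribution and main results.}
\begin{enumerate}
\item Theorem \ref{thm:BSDE} solves quadratic systems under the condition (AB) of \cite{XZ} alone. It covers, in particular, all bounded continuous generators.
\item Theorem \ref{thm:general} treats several stocks and all bounded data. Economies with a nondegenerate equilibrium are dense in the uniform norm, and a generic economy has a unique equilibrium. With a prescribed volatility, equilibrium always exists. This is a continuous-time counterpart of \cite{DS}. Density results for complete markets are in \cite{KP}, and generic well-posedness of BSDEs appears in \cite{BMO,Wang}.
\item Theorem \ref{thm:Markov} contains \cite[Theorem 3.4]{ESX} and removes all its smoothness and integrability assumptions on the payoffs. Digital, linear and option payoffs are now allowed.
\item Theorem \ref{thm:nonunique} answers the uniqueness question of \cite{ESX} in the negative, under the hypotheses of that paper.
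\end{enumerate}
Neither nondegeneracy nor uniqueness holds in every economy, so Theorem \ref{thm:general} must allow exceptions. We do not decide whether every exceptional economy has a possibly degenerate equilibrium. For these economies we prove only that a relaxed solution exists.

\medskip

\noindent{\bf Structure of the paper.} The model is in \S\ref{sec:model}, the equilibrium theorems in \S\ref{sec:main}, and the example in \S\ref{sec:example}. The BSDE theorem is stated in \S\ref{sec:BSDE} and proved in \S\ref{sec:construction}. The Markovian case occupies \S\ref{sec:Markov}. The remaining proofs are in \S\ref{sec:proofs}, and open questions in \S\ref{sec:future}.

\medskip

\noindent{\bf Notation and conventions.} The filtration $(\F_t)_{t\in[0,1]}$ is the augmented filtration of a $d$-dimensional Brownian motion $W$, and $\E_t=\E[\,\cdot\,|\F_t]$. Volatilities of scalar processes are row vectors. For a matrix $\Pi$ we put $\Pi[z]=z\Pi z^\top$, and $|\cdot|$ is the Euclidean or Frobenius norm. Projections are orthogonal. We write $Z\in\bmo$ if $\E_\tau\int_\tau^1|Z|^2\dd t$ is bounded uniformly over stopping times $\tau$; see \cite{Kaz} for the standard properties of this class. Predictable choices are made by the measurable selection theorem without further comment. Vectors $a_1,\dots,a_J$ \emph{positively span} $\R^N$ if, for some $C$,
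\begin{equation}\label{span}
|y|\le C\max_j a_j^\top y\qquad\text{for all }y\in\R^N .
\end{equation}

\section{The model}\label{sec:model}

We use the scaled model of \cite[\S2]{ESX}, with $m\le d$ stocks in place of one. The interest rate is zero. The stocks are in supply $\mathbf n\in\R^m$ and pay the dividend vector $\xi$ at time $1$. There are $I$ agents, with relative risk tolerances $\alpha^i>0$, $\sum_i\alpha^i=1$, and endowments $E^i$. Agent $i$ maximizes $-\E\exp(-(\theta^i\cdot S)_1-E^i)$. A bar denotes the weighted average over agents, as in $\bar z=\sum_i\alpha^iz^i$.

\begin{defn}
Let $S$ be an $\R^m$-valued semimartingale with $S_1=\xi$, and let $\theta^1,\dots,\theta^I$ be $S$-integrable. The pair $(\theta,S)$ is a \emph{Radner equilibrium} if $\bar\theta=\mathbf n$ and the following holds for each $i$. The variable $\exp(-(\theta^i\cdot S)_1-E^i)$ is integrable, and $S$ and $\theta^i\cdot S$ are martingales under the probability $\Q^i$ whose density is proportional to it.
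\end{defn}

The martingale condition makes $\theta^i$ optimal \cite[Lemma 2.2]{ESX}. Replacing $E^i$ by $E^i+\mathbf n\xi$ and $\theta^i$ by $\theta^i-\mathbf n$ leaves $\Q^i$ unchanged. We therefore assume from now on that $\mathbf n=0$. An \emph{economy} is a random vector $G=(E^1,\dots,E^I,\xi)$.

\section{Radner equilibria and relaxed solutions of a BSDE system}\label{sec:main}

For an $m\times d$ matrix $\zeta$, let $P_\zeta$ be the projection onto its row space. Let $\mathcal P(\zeta)$ be the set of projections $P$ of rank at most $m$ with $\zeta P=\zeta$, and let $\mathcal P_m(\zeta)$ consist of those of rank $m$. Consider the system
\begin{equation}\label{sys}
\dd Y^i=F^i(Z,\Pi)\,\dd t+Z^i\dd W,\qquad \dd S=\zeta(\bar Z^\top\dd t+\dd W),
\end{equation}
where
\[
F^i(z,\Pi)=\tfrac12|z^i|^2-\tfrac12\Pi[z^i-\bar z].
\]
A solution, with $\int(|Z|^2+|\zeta|^2)\dd t<\infty$, is called \emph{relaxed} if $\Pi\in\conv\mathcal P(\zeta)$. It is \emph{saturated} if $\Pi\in\conv\mathcal P_m(\zeta)$, and \emph{exact} if $\Pi=P_\zeta$. It is \emph{nondegenerate} if $\rank\zeta=m$ holds $\dd t\times\dd\PP$-a.e. A nondegenerate relaxed solution is exact, since $\mathcal P(\zeta)=\{P_\zeta\}$ when $\rank\zeta=m$. Saturated solutions play the role of the pseudo-equilibria of \cite{DS}. Boundedness of a solution refers to $(Y,S)$.

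If $0\le\Pi\le\mathrm{Id}$ and $\zeta\Pi=\zeta$, then for every row vector $c\in\R^m$
\begin{equation}\label{key}
\tfrac12|z^i+c\zeta|^2-F^i(z,\Pi)-c\zeta\bar z^\top=\tfrac12\Pi[z^i-\bar z+c\zeta]\ge0,
\qquad \textstyle\sum_i\alpha^iF^i(z,\Pi)\ge0 .
\end{equation}
Let $\K_R$ be the compact convex set of all $(y,s)$ with $\min_iy^i\ge-R$, $\bar y\le R$ and $|s|\le R$. The next three results are proved in \S\ref{sec:proofs}.

\begin{lem}\label{lem:invariant}
A bounded relaxed solution has $(Z,\zeta)\in\bmo$. If its terminal value lies in $\K_R$, then it stays in $\K_R$.
\end{lem}

\begin{prop}\label{prop:char}
An exact solution with $(Y_1,S_1)=G$ and $(Z,\zeta)\in\bmo$ yields a Radner equilibrium with price $S$. If $G$ is bounded, every Radner equilibrium arises from a bounded exact solution, and $\theta^i\zeta=(\bar Z-Z^i)P_\zeta$.
\end{prop}

\begin{lem}[Correction]\label{lem:correct}
Let $(Y,S)$ be a relaxed solution between stopping times $T\le T'$, and let $\eps>0$. There is an exact solution $(Y',S')$ with the same value at $T$ such that $|Y'-Y|+|S'-S|\le\eps$ on $[T,T']$. If $(Y,S)$ is saturated, $(Y',S')$ can be taken nondegenerate.
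\end{lem}

Let $\mathcal E_R$ be the set of $\K_R$-valued economies with the $L^2$ metric. It is complete, and every bounded economy lies in some $\mathcal E_R$.

\begin{thm}\label{thm:general}
Let $m\le d$ and $I$ be arbitrary.
\begin{enumerate}
\item[(i)] Every bounded economy is the terminal value of a bounded saturated solution.
\item[(ii)] For every bounded economy $G$ and every $\eps>0$, some economy $G'$ with $\|G'-G\|_\infty\le\eps$ has a nondegenerate Radner equilibrium.
\item[(iii)] For each $R>0$, all economies in a dense $G_\delta$ subset of $\mathcal E_R$ have exactly one Radner equilibrium, and it is nondegenerate.
\item[(iv)] Let the endowments be bounded, and let $P$ be any predictable projection-valued process. There is $\lambda\in\bmo$ such that the market with prices $\int P(\lambda^\top\dd t+\dd W)$, in zero net supply, is in equilibrium.
\end{enumerate}
\end{thm}

Part (iv), with $d=2$ and $P=\mathrm{diag}(1,0)$, is the exponential utility model of \cite{KXZ} without a smallness condition. The perturbation in (ii) cannot be omitted: if $\xi$ is $\F_{1/2}$-measurable, then $\zeta=0$ after time $1/2$. In the setting of \cite{ESX} it can be omitted, under much weaker hypotheses than theirs.

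\begin{ass}\label{ass:X}
The economy is $G=g(X_1)$, where $\dd X=b(t,X)\dd t+\sigma(t,X)\dd W$ and $X_0\in\R^d$. The drift $b$ is bounded and Borel. The matrix $\sigma$ is bounded and Lipschitz in $(t,x)$, and $A=\sigma\sigma^\top$ is uniformly elliptic. The function $g$ is Borel and, for some $L$,
\[
|g(x)-g(x')|\le L(1+|x-x'|)\qquad\text{for all }x,x'.
\]
\end{ass}

The process $X$ exists as a strong solution by \cite{Ver}. All bounded Borel functions and all Lipschitz functions $g$ qualify. This includes the data of \cite[Examples 4.3 and 4.4]{ESX}, which the existence theorem of that paper does not cover.

\begin{thm}\label{thm:Markov}
Let $m=1$ and let Assumption \ref{ass:X} hold. Then a Radner equilibrium exists. A nondegenerate one exists if and only if $\xi$ is not almost surely constant.
\end{thm}

\section{An economy with a continuum of equilibria}\label{sec:example}

Let $m=1$, $I=2$, $\alpha^1=\alpha^2=\frac12$ and $B=W^1$. Put
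\begin{equation}\label{example}
\xi=e^{-B_1^2/2},\qquad E^1=-E^2=(B_1+B_1^2)\,\xi .
\end{equation}
For $d=1$ this economy, written with unit supply, satisfies \cite[Assumption 3.3]{ESX}.

\begin{thm}\label{thm:nonunique}
For $d=1$ and for $d=2$, the initial prices $S_0$ of the Radner equilibria of \eqref{example} fill an interval of positive length. For $d=2$ this is already true of the nondegenerate equilibria.
\end{thm}

The price has little volatility when $B$ is near $0$. Holding it constant there interrupts risk sharing. The small pricing error this causes can be justified by later interruptions. Continuation values thus act as promises, as in the theory of repeated games \cite{APS}.

\begin{proof}
Put $\rho=e^{-\bar Y}$ and $w=\frac12(Y^1-Y^2)$. Suppose that all volatilities point along $B$, and take $\Pi=\pi$ if $d=1$ and $\Pi=\mathrm{diag}(\pi,1-\pi)$ if $d=2$. Then \eqref{sys} reads
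\begin{equation}\label{reduced}
\dd\rho=-\rho(V\dd t+\bar Z\dd B),\qquad \dd w=z(\dd B+\bar Z\dd t),\qquad \dd S=\zeta(\dd B+\bar Z\dd t),
\end{equation}
with $V=\frac12(1-\pi)z^2$. Any coefficients with $0\le V\le z^2/2$ and $V\zeta=0$ give a relaxed solution, which is saturated if $d=2$. When $V=0$, \eqref{reduced} says that $U=\rho(1,w,S)$ is a local martingale.

Let $u=(1,w_0,s_0)$ solve $\partial_tu+\frac12\partial_x^2u=0$ with $u(1,B_1)=(1,E^1,\xi)$; we call solutions of this equation caloric. The derivatives of $u$ are bounded. With $p=(2-t)^{-1/2}$,
\[
u(t,0)=(1,\,p-p^3,\,p),\qquad \partial_xw_0(t,0)=p^3,\qquad \partial_xs_0(t,0)=0 .
\]
Put $\tau_n=4^{-n}$, $\eps_n=\tau_n^{36}$ and $J_n=[1-2\tau_n,1-\tau_n]$. Let $T_n$ be the first zero of $B$ in $J_n$, with $T_n=\infty$ if there is none, and let
\[
q_n(t)=\E_t\big[u(T_n,0)1_{\{T_n<\infty\}}\big].
\]
Fix a large $n_0$; implied constants do not depend on it. We build $U$ forward in time, alternating between waiting phases and windows. The construction carries weights $\lambda_k\in[\eps_k/2,2\eps_k]$, $k\ge n_0$. Initially $\lambda_{n_0}\in[\eps_{n_0},2\eps_{n_0}]$ is arbitrary and $\lambda_k=\eps_k$ for $k>n_0$.

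\emph{Step 1: waiting phases.} Let $n$ be the index of the last window, with $n=n_0-1$ at time $0$. Until the first finite $T_k$ with $k>n$, set
\begin{equation}\label{wait}
U_t=u(t,B_t)+\sum_{k>n}\lambda_kq_k(t).
\end{equation}
Given the weights, this is a martingale of the form $\hat U(t,B_t)$, with $\hat U$ bounded and caloric for $x\ne0$. So $S$ is an analytic function of $x$ on each open half-line. This function is not constant, because it is within $O(\eps_{n_0})$ of $s_0$, while $s_0(t,0)\ge2^{-1/2}$ and $s_0(t,\pm\infty)=0$. Hence $\zeta\neq0$ a.e., and the solution is exact.

\emph{Step 2: windows.} Suppose a waiting phase ends at $T=T_n$. Drop the index $n$ from $\tau_n,\eps_n,\lambda_n$, and put $q=\sum_{k>n}\lambda_kq_k=O(\eps)$. Then $U_T=(1+\lambda)u(T,0)+q(T)$. Set
\[
\mu=\tau^{-11},\qquad \ell=\tau^{24},\qquad \kappa=\tau^{41},\qquad \Lambda=\log(1/\tau).
\]
Let $\psi(x)=x^2/(2\ell)$ for $|x|\le\ell$ and $\psi(x)=|x|-\ell/2$ otherwise. For $t\ge T$ define
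\[
M_t=\int_T^t1_{\{|B_r|\le\ell\}}\partial_xs_0(r,B_r)\,\dd B_r,\qquad
\Phi_t=\lambda\,\frac{\exp\big(-\mu\psi(B_t)-\frac12\mu^2(t-T)\big)}{\cosh(M_t/\kappa)} .
\]
Let $T'$ be the first time at which $\Phi=\lambda\tau^4$. On $[T,T']$ we have $\Phi\le\lambda$ and
\begin{equation}\label{window}
|B|=O(\tau^{11}\Lambda),\qquad T'-T=O(\tau^{22}\Lambda),\qquad |M|=O(\eps\tau^5\Lambda).
\end{equation}
Since $\partial_xs_0=O(\ell)$ for $|x|\le\ell$, It\^o's formula gives $\dd\Phi=\Phi(-\gamma\,\dd t+\beta\,\dd B)$ with $\beta=O(\tau^{-17})$. Here $\gamma=0$ when $|B|>\ell$. When $|B|\le\ell$,
\[
\gamma=\frac{\mu}{2\ell}+O\Big(\mu^2+\frac{\mu\ell}{\kappa}+\frac{\ell^2}{\kappa^2}\Big)=\tfrac12\tau^{-35}+O(\tau^{-34}).
\]
On $[T,T']$ take
\[
\rho=\rho_T\frac{1+\Phi}{1+\lambda},\qquad z=\partial_xw_0(t,B),\qquad \zeta=1_{\{|B|>\ell\}}\partial_xs_0(t,B),
\]
and define $w$ and $S$ by \eqref{reduced}. Then $V=\gamma\Phi/(1+\Phi)$ satisfies $0\le V\le C\tau\le z^2/2$ and $V\zeta=0$. So this is a relaxed solution. Moreover $\bar Z=-\beta\Phi/(1+\Phi)$, whence $\int_T^{T'}|\bar Z|\dd t=O(\eps\tau^5\Lambda)$. Replace this solution by an exact one, using Lemma \ref{lem:correct} with tolerance $\eps\tau^4$.

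Up to errors $O(\eps\tau^4)$, the increments of $w$ and $S$ over the window are those of $w_0(t,B_t)$ and $s_0(t,B_t)$, and $\rho_{T'}=\rho_T/(1+\lambda)$. Therefore
\begin{align*}
U_{T'}&=\frac{U_T}{1+\lambda}+\frac{\rho_T}{1+\lambda}\big(u(T',B_{T'})-u(T,0)\big)+O(\eps\tau^4)\\
&=u(T',B_{T'})+q(T')+O(\eps\tau^4).
\end{align*}
The second line uses \eqref{window}, $\rho_T=1+O(\eps)$, and the estimate
\[
q(T')-q(T)=O\big(\eps|B_{T'}|\tau^{-1/2}+\eps(T'-T)\tau^{-1}\big).
\]
The latter holds because $q$ is a caloric function of size $O(\eps)$ before time $1-\tau/2$.

\emph{Step 3: absorbing the error.} Let $t_i\in J_{n+i}$ and $p_i=p(t_i)$ for $i=1,2,3$. The determinant of the vectors $u(t_i,0)$ is, up to a fixed sign,
\[
(p_1+p_2+p_3)\prod_{i<j}(p_j-p_i)\ge c\tau^3 .
\]
By Brownian scaling, $\PP(T_{n+i}<\infty\,|\,\F_{T'})\ge c$. By multilinearity, the bounded vectors $q_{n+i}(T')$ then have a determinant of modulus at least $c\tau^3$. We can therefore restore \eqref{wait} at $T'$ exactly, by changing $\lambda_{n+1},\lambda_{n+2},\lambda_{n+3}$ by $\F_{T'}$-measurable amounts $O(\eps\tau)$. For large $n_0$ these amounts are below $\eps_{n+3}/10$. Each weight is changed at most three times, so it stays in its range. A new waiting phase begins at $T'$.

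\emph{Step 4: conclusion.} Since $B_1\ne0$, almost surely only finitely many windows occur. In the last waiting phase all the $q_k$ in \eqref{wait} end at $0$, so $U_1=u(1,B_1)$. We have built a bounded exact solution, which is nondegenerate if $d=2$. It yields an equilibrium by Lemma \ref{lem:invariant} and Proposition \ref{prop:char}.

The price $S_0$ is the ratio of the third to the first coordinate of $U_0$, and is close to $2^{-1/2}$. For $q_{n_0}(0)$ that ratio is close to $1$. Hence $S_0$ is a nonconstant continuous function of $\lambda_{n_0}$.
\end{proof}

\section{Quadratic BSDE systems with measurable generators}\label{sec:BSDE}

Let $f(t,\omega,y,z)\in\R^N$ be defined for $y\in\R^N$ and $z\in\R^{N\times d}$. We take it jointly measurable for the predictable and Borel $\sigma$-algebras.

\begin{ass}\label{ass:AB}
There are a constant $K$ and vectors $a_1,\dots,a_J$ positively spanning $\R^N$ such that
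\begin{equation}\label{AB}\tag{AB}
|f|\le K(1+|z|^2),\qquad a_j^\top f\le K+\tfrac12|a_j^\top z|^2,\quad j=1,\dots,J .
\end{equation}
\end{ass}

Write $\hat f(t,y,z)=\bigcap_{\delta>0}\overline{\conv}\,f(t,B_\delta(y,z))$, where $B_\delta$ denotes a ball. At a point of continuity of $f(t,\cdot)$, this set is $\{f(t,y,z)\}$.

\begin{thm}\label{thm:BSDE}
Let Assumption \ref{ass:AB} hold and let $G$ be bounded. There are a bounded continuous adapted process $Y$, a process $Z\in\bmo$ and a predictable process $h$ such that
\[
Y_t=G+\int_t^1h_s\,\dd s-\int_t^1Z_s\,\dd W_s,\qquad h_t\in\hat f(t,Y_t,Z_t)\quad \dd t\times\dd\PP\text{-a.e.}
\]
In particular, if $f$ is continuous in $(y,z)$, the BSDE with data $(G,f)$ has a solution adapted to $W$.
\end{thm}

\begin{rem}
The Bensoussan--Frehse condition used in \cite{XZ,ESX} is not needed. On the other hand, \eqref{AB} does not allow the additional term of their condition (wAB). Theorem \ref{thm:BSDE} therefore does not contain \cite[Theorem 5.2]{ESX}.
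\end{rem}

\section{Construction of a solution}\label{sec:construction}

\subsection{Bounds and approximations}

The following estimates are known; compare \cite{XZ,JZ}.

\begin{lem}\label{lem:apriori}
Let $Y$ be bounded, with $\dd Y=-h\,\dd t+Z\dd W$ and $a_j^\top h\le K+\frac12|a_j^\top Z|^2$ for all $j$. Then each $\exp(a_j^\top Y_t+Kt)$ is a submartingale, and $\|Y\|_\infty\le C(1+\|Y_1\|_\infty)$. On any stochastic interval, the $\bmo$ norm of $Z$ is bounded in terms of a bound for $Y$ on that interval.
\end{lem}

\begin{proof}
It\^o's formula gives the first claim, and \eqref{span} then gives the second. The drift of $\exp(2a_j^\top Y_t+2Kt)$ is at least $c|a_j^\top Z|^2$. Since the $a_j$ span $\R^N$, the third claim follows.
\end{proof}

To define $f_k$, mollify $f$ in $(y,z)$ with a symmetric kernel supported in $B_{1/k}$. Then multiply by a smooth compactly supported function of $z$ with values in $[0,1]$ and equal to $1$ for $|z|\le k$. Each $f_k$ is bounded and Lipschitz. After enlarging $K$, all the $f_k$ satisfy \eqref{AB}.

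Let $D=\Q\cap[0,1]$. For $s\in D$, let $\mathcal A^k_s$ be the set of solutions $Y$ on $[s,1]$ of the Lipschitz BSDEs with terminal value $G$ and generator $f_{n_t}$. Here $n$ ranges over the bounded predictable processes with values in $\{k,k+1,\dots\}$. These sets are nonempty and have the following properties.
\begin{enumerate}
\item[(a)] They decrease in $k$, and consist of adapted processes bounded by a common constant $R$.
\item[(b)] $\mathcal A^k_s$ is \emph{$s$-stable}: with $Y$ and $Y'$ it contains $1_\Gamma Y+1_{\Gamma^c}Y'$ for every $\Gamma\in\F_s$.
\item[(c)] For $s<t$, each element of $\mathcal A^k_t$ is the restriction of an element of $\mathcal A^k_s$.
\end{enumerate}
Property (a) comes from Lemma \ref{lem:apriori}. For (b), paste the two index processes. For (c), take $n=k$ on $[s,t]$.

\subsection{The selection principle}

\begin{prop}\label{prop:select}
For any nonempty sets $\mathcal A^k_s$ with properties {\rm(a)--(c)}, there are $Y^k\in\mathcal A^k_0$ such that $Y^k_r$ converges in $L^2$ for every $r\in D$.
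\end{prop}

Let $\mathbb B=\{(y,q):|y|^2\le q\le R^2\}$, a compact convex set. Let $M_s$ be the set of families $x=(x_r)_{r\in D,\,r\ge s}$ of $\mathbb B$-valued random variables. For $t>s$, write $x|_t\in M_t$ for the restriction of $x$. We regard $\mathcal A^k_s$ as a subset of $M_s$ through $x_r=(Y_r,|Y_r|^2)$.

Say that $x^k\to x$ in $M_s$ if
\[
\E_s[\chi\,(x^k_r-x_r)]\to0\quad\text{in probability, for all $r$ and all bounded }\chi .
\]
It suffices to test against a sequence $(\chi_l)$ of bounded variables that is dense in $L^1$. Hence $M_s$ is separable and metrizable. Convergence in $M_s$ implies weak $L^2$ convergence of each coordinate. The closure of an $s$-stable set is $s$-stable, and it is also stable under pasting along countable $\F_s$-measurable partitions.

\begin{lem}\label{lem:compact}
\begin{enumerate}
\item[(i)] For any sequence $(x^k)$ in $M_s$, there are $\F_s$-measurable integers $k_1<k_2<\cdots$ such that $x^{k_j}$ converges in $M_s$.
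\item[(ii)] A totally ordered family of nonempty closed $s$-stable subsets of $M_s$ has nonempty intersection.
\item[(iii)] Let $s<t$, let $A^k\subset M_s$ be decreasing and $s$-stable, and let $x^k\in A^k$. If $x^k|_t\to x$ in $M_t$, then $x$ is the restriction of an element of $\bigcap_k\overline{A^k}$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) The $\F_s$-measurable arrays $(\E_s[\chi_lx^k_r])_{l,r}$ take values in a compact metric space, namely a countable product of balls. As in \cite{KS}, they have a measurable subsequence that converges almost surely. To obtain it, cover the space at stage $j$ by finitely many sets of diameter $1/j$. Keep the indices that fall in the first set visited infinitely often, and let $k_j$ be the first kept index above $k_{j-1}$. Then $\E[\chi_lx^{k_j}_r]$ converges for each $l$, so $x^{k_j}_r$ converges weakly to a $\mathbb B$-valued variable $x_r$. The almost sure limit of $\E_s[\chi_lx^{k_j}_r]$ is necessarily $\E_s[\chi_lx_r]$.

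(ii) By the Lindel\"of property, it suffices to treat a decreasing sequence of sets $C^k$. Pick $x^k\in C^k$ and apply (i). Since $k_j\ge j$, we have $x^{k_j}\in C^j$. The limit lies in every $C^j$.

(iii) After passing to a deterministic subsequence, all the $\E_t[\chi_lx^k_r]$ with $r\ge t$ converge almost surely. Apply (i). We have $x^{k_j}\in\overline{A^j}$, so the limit $\tilde x$ lies in every $\overline{A^j}$. Since $k_j$ is $\F_t$-measurable, $x^{k_j}|_t$ still converges to $x$ in $M_t$. Uniqueness of weak limits gives $\tilde x|_t=x$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:select}]
Put $C^*_s=\bigcap_k\overline{\mathcal A^k_s}$, with closures taken in $M_s$. On $\F_s$-measurable coordinates, convergence in $M_s$ is convergence in probability. Writing $x_r=(y_r,q_r)$, we therefore have
\begin{equation}\label{parab}
q_s=|y_s|^2\qquad\text{for every }x\in C^*_s .
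\end{equation}
Call a family $(C_s)_{s\in D}$ \emph{consistent} if it has the following two properties:
\begin{itemize}
\item each $C_s$ is a nonempty closed $s$-stable subset of $C^*_s$;
\item for $s<t$, each element of $C_t$ is the restriction of an element of $C_s$.
\end{itemize}
The family $(C^*_s)$ is consistent, by (c) and Lemma \ref{lem:compact} (ii), (iii).

\emph{Step 1: a minimal consistent family exists.} Consider a chain of consistent families $(C^\iota_s)$, ordered by inclusion. The sets $\bigcap_\iota C^\iota_s$ are nonempty by Lemma \ref{lem:compact} (ii). If $x\in\bigcap_\iota C^\iota_t$ and $s<t$, the sets $\{\tilde x\in C^\iota_s:\tilde x|_t=x\}$ are nonempty, closed and $s$-stable. By the same lemma they have a common point. So the intersection of the chain is consistent. Zorn's lemma gives a minimal consistent family $(C_s)$.

\emph{Step 2: use of minimality.} Fix $r\in D$, $r>0$. For $s<r$, the set
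\[
H_s=\{x\in C_s:x|_r\in C_r\}
\]
is nonempty and $s$-stable. Put $C'_s=\overline{H_s}$ for $s<r$, and $C'_s=C_s$ for $s\ge r$. We check that $(C'_s)$ is consistent. Let $s<t$ and $x\in C'_t$.
\begin{itemize}
\item If $r\le s$, there is nothing to prove.
\item If $s<r\le t$, extend $x$ first to an element of $C_r$ and then to an element of $C_s$. The result lies in $H_s$.
\item If $t<r$, then $x$ is a limit of elements of $H_t$. Their extensions to $C_s$ lie in $H_s$. Lemma \ref{lem:compact} (iii), with $A^k=H_s$, extends $x$ to an element of $\overline{H_s}$.
\end{itemize}
By minimality $C'_0=C_0$, that is, $H_0$ is dense in $C_0$. By \eqref{parab}, the function
\[
\varphi_r(x)=\E[q_r-|y_r|^2]\ge0
\]
thus vanishes on a dense subset of $C_0$. For $r=0$ it vanishes on all of $C_0$.

\emph{Step 3: Baire's theorem.} Since $\F_0$ is trivial, $C_0$ is compact by Lemma \ref{lem:compact} (i). The $L^2$ norm is weakly lower semicontinuous, so $\varphi_r$ is upper semicontinuous. Its zero set is therefore a dense $G_\delta$. Hence some $x\in C_0$ has $\varphi_r(x)=0$ for all $r\in D$. As $x\in C^*_0$, it is the limit in $M_0$ of a sequence $Y^k\in\mathcal A^k_0$. For each $r$, we have $Y^k_r\to y_r$ weakly and $\E|Y^k_r|^2\to\E q_r=\E|y_r|^2$. The convergence is therefore strong.
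\end{proof}

\subsection{Passage to the limit}\label{sec:limit}

\begin{proof}[Proof of Theorem \ref{thm:BSDE}]
Take $Y^k$ from Proposition \ref{prop:select}, with volatilities $Z^k$ and generator values $h^k$. Let $y_r=\lim_kY^k_r$ for $r\in D$. Each process $\exp(a_j^\top y_r+Kr)$, $r\in D$, is a bounded submartingale. Hence $y$ has one-sided limits along $D$. Put $Y_t=y_{t+}$ for $t<1$ and $Y_1=G$.

The submartingale property and right-continuity of the filtration give $a_j^\top(Y_r-y_r)\ge0$ for all $j$. So $Y_r=y_r$ by \eqref{span}. In a Brownian filtration, the martingale part of a bounded c\`adl\`ag submartingale is continuous, so all its jumps are upward. Thus $a_j^\top(Y_t-Y_{t-})\ge0$ for all $j$, and $Y$ is continuous, again by \eqref{span}.

Let $\pi\subset D$ be a partition of mesh $|\pi|$. For $t\in[0,1]$, let $r$ be the first point of $\pi$ with $r\ge t$. By Lemma \ref{lem:apriori},
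\[
a_j^\top(Y^k_t-Y_t)\le K|\pi|+\log\E_t\,e^{a_j^\top(Y^k_r-Y_t)}\le K|\pi|+C\,\E_t|Y^k_r-Y_t| .
\]
Let $\varpi$ be the modulus of continuity of $Y$. From \eqref{span} and Doob's inequality,
\[
\Big\|\sup_t|Y^k_t-Y_t|\Big\|_{2}\le C|\pi|+C\Big\|\max_{r\in\pi}|Y^k_r-Y_r|+\varpi(|\pi|)\Big\|_2 .
\]
Letting $k\to\infty$ and then $|\pi|\to0$ shows that the left side tends to zero.

The $Z^k$ are bounded in $\bmo$, so the variables $\int|h^k|\dd t$ are bounded in $L^2$. It\^o's formula gives
\[
\E\int_0^1|Z^k-Z^l|^2\dd t\le2\,\E\Big[\sup_t|Y^k_t-Y^l_t|\int_0^1|h^k-h^l|\,\dd t\Big]\longrightarrow0 .
\]
So $Z^k\to Z$ in $L^2(\dd t\times\dd\PP)$, and $Z\in\bmo$ by Fatou's lemma. The $h^k$ are then uniformly integrable. Along a subsequence, $Z^k\to Z$ a.e.\ and $h^k\to h$ weakly in $L^1$, so the equation passes to the limit. For a.e.\ $(t,\omega)$ and each $\delta>0$, the values $h^k_t$ eventually lie in $\overline{\conv}\,f(t,B_\delta(Y_t,Z_t))$. Mazur's lemma gives $h\in\hat f(\cdot,Y,Z)$.
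\end{proof}

\subsection{The equilibrium generator}\label{sec:generator}

Choose a Borel map $\zeta\mapsto\hat P(\zeta)\in\mathcal P_m(\zeta)$, and put
\begin{equation}\label{gen}
f(z,\zeta)=-\big(F(z,\hat P(\zeta)),\ \zeta\bar z^\top\big)\in\R^{I+m}.
\end{equation}
By \eqref{key}, $f$ satisfies \eqref{AB} with the positively spanning vectors
\begin{equation}\label{vectors}
(\alpha,0)\qquad\text{and}\qquad-(e_i,c),\quad 1\le i\le I,\quad c\in\{0,\pm e_1,\dots,\pm e_m\}.
\end{equation}
The drift of every relaxed solution obeys the same inequalities. The map $\zeta\mapsto\conv\mathcal P_m(\zeta)$ is upper semicontinuous with compact convex values, and $F$ is affine in $\Pi$. Therefore
\begin{equation}\label{hull}
\hat f(z,\zeta)\subset\big\{-(F(z,\Pi),\zeta\bar z^\top):\Pi\in\conv\mathcal P_m(\zeta)\big\}.
\end{equation}

\section{Markovian solutions and nondegeneracy}\label{sec:Markov}

In this section $m=1$ and Assumption \ref{ass:X} holds. We let $f$ be the function \eqref{gen} and $\mathcal L$ the generator of $X$. We use the interior $W^{1,2}_p$ estimates \cite[Chapter VII]{Lie} and the It\^o--Krylov formula \cite[\S2.10]{Kry}.

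\begin{prop}\label{prop:Markov}
There is $v\in\bigcap_{p<\infty}W^{1,2}_{p,\mathrm{loc}}([0,1)\times\R^d)$ with
\[
|v(t,x)-g(x)|\le C,\qquad|\nabla v(t,x)|\le C(1-t)^{-1/2},
\]
such that $(Y_t,S_t)=v(t,X_t)$ is a relaxed solution with terminal value $G$. Its volatility $(Z,\zeta)=(\nabla v\,\sigma)(t,X_t)$ is in $\bmo$.
\end{prop}

\begin{proof}
\emph{Step 1: approximation.} Truncate and mollify $g$ to obtain $g_k\in C^\infty_b$ with $g_k\to g$ a.e. The $g_k$ satisfy the condition of Assumption \ref{ass:X} with a common constant. Linear theory and a contraction argument give bounded solutions, with bounded gradients, of
\[
\partial_tv_k+\mathcal Lv_k+f_k(\nabla v_k\,\sigma)=0,\qquad v_k(1,\cdot)=g_k .
\]
By Lemma \ref{lem:apriori},
\begin{equation}\label{barrier}
a_j^\top v_k(t,x)\le K(1-t)+\log\E\exp\big(a_j^\top g_k(X^{t,x}_1)\big).
\end{equation}
The increments of $X$ have Gaussian tails, so \eqref{span} gives $|v_k(t,x)-g_k(x)|\le C$.

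\emph{Step 2: the gradient bound.} Suppose that $\Theta_k=\sup\sqrt{1-t}\,|\nabla v_k|\to\infty$ along a subsequence. Choose $(t_k,x_k)$ at which this quantity is at least $\Theta_k/2$. Put $r_k=|\nabla v_k(t_k,x_k)|^{-1}$, so that $r_k\to0$, and
\[
u_k(t,x)=v_k(t_k+r_k^2t,\,x_k+r_kx)-g_k(x_k),\qquad0\le t\le\Theta_k^2/8 .
\]
Then $|\nabla u_k|\le3$, $|\nabla u_k(0,0)|=1$ and $|u_k|\le C(1+r_k|x|)$. With $A_k$ the rescaled coefficient matrix, $\partial_tu_k+\frac12\tr(A_k\nabla^2u_k)$ is bounded.

Along a further subsequence, $A_k$ tends to a constant elliptic matrix $A_\infty$. The $u_k$ and their gradients converge locally uniformly on $[0,\infty)\times\R^d$. The limit $u$ is bounded, and $|\nabla u(0,0)|=1$. By \eqref{AB},
\[
\big(\partial_t+\tfrac12\tr(A_\infty\nabla^2)\big)e^{a_j^\top u}\ge0\qquad\text{for all }j .
\]
Let $B$ be a Brownian motion with covariance $A_\infty$. The processes $\exp(a_j^\top u(t+s,x+B_s))$ are bounded submartingales in $s$. Hence $u(t+s,x+B_s)$ converges almost surely. Its limit is a tail variable, and so is a constant $c$. This constant does not depend on $(t,x)$, because the laws of $x+B_{T-t}$ merge in total variation as $T\to\infty$. The submartingale property gives $a_j^\top(u-c)\le0$ for all $j$. So $u\equiv c$, a contradiction.

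\emph{Step 3: the limit.} A subsequence of $(v_k,\nabla v_k)$ now converges locally uniformly on $[0,1)\times\R^d$ to $(v,\nabla v)$. As in \S\ref{sec:limit}, the weak limit of $f_k(\nabla v_k\sigma)$ lies in $\hat f(\nabla v\,\sigma)$. By \eqref{hull}, $v(t,X_t)$ is a relaxed solution on $[0,1)$. Since $X^{t,x}_1$ has a density, \eqref{barrier} gives
\[
a_j^\top v(t,X_t)\le K(1-t)+\log\E_t\,e^{a_j^\top G}.
\]
Letting $t\to1$ and using \eqref{span}, we get $v(t,X_t)\to G$.

Between successive unit displacements of $X$, the process $v(t,X_t)$ oscillates by at most $C$. Apply Lemma \ref{lem:apriori} to its increment on each such interval. The conditional expected number of these intervals after any stopping time is bounded. Hence $(Z,\zeta)\in\bmo$.
\end{proof}

Put $Q_r=[t_0,t_0+r^2)\times B_r(x_0)$. We need the following unique continuation and backward uniqueness statement. It is \cite[Lemmas 7.7 and 7.10]{ESX}, and for bounded lower order terms it goes back to \cite{EF,LM}.

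\begin{thm}\label{thm:UC}
Let $A$ be bounded, Lipschitz and uniformly elliptic. Suppose that the function $u\in W^{1,2}_2((t_0,T)\times\R^d)$ satisfies
\[
|\partial_tu+\tfrac12\nabla\cdot(A\nabla u)|\le C(|u|+|\nabla u|).
\]
If $\sup_{Q_r}|u|=O(r^q)$ as $r\to0$ for every $q$, then $u\equiv0$.
\end{thm}

In \cite{ESX}, and for scalar BSDEs in \cite{BS}, unique continuation is applied to the gradient of the solution. We apply it to the price itself, so that the coefficients need not be differentiated. The density point argument is adapted from \cite{ESX,Reg}.

\begin{proof}[Proof of Theorem \ref{thm:Markov}]
If $\xi$ is constant, then $S=\xi$ in every equilibrium, and $\theta=0$ gives one. Assume that $\xi$ is not constant. Let $s$ be the last component of $v$, and $\bar v$ the weighted average of the others. Then
\[
\partial_ts+\mathcal Ls-\nabla s\,A\,\nabla\bar v^\top=0 .
\]
This is a linear equation whose drift is bounded on $[0,T]\times\R^d$ for each $T<1$.

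Suppose that $\mathcal N=\{\nabla s=0\}$ has positive measure. Almost everywhere on $\mathcal N$ we have $\nabla^2s=0$, and hence $\partial_ts=0$. Let $(t_0,x_0)$, with $t_0<1$, be a density point of $\mathcal N$ for the cylinders $Q_r$. Fix $p>d+1$. Morrey's inequality, H\"older's inequality and the interior $W^{1,2}_{2p}$ estimate give, for small $r$,
\[
\osc_{Q_r}s\le C\Big(\frac1{|Q_r|}\int_{Q_r}\big(r|\nabla s|+r^2|\partial_ts|\big)^p\Big)^{1/p}
\le C\Big(\frac{|Q_r\setminus\mathcal N|}{|Q_r|}\Big)^{1/(2p)}\osc_{Q_{2r}}s .
\]
The last prefactor tends to zero. By iteration, $\osc_{Q_r}s=O(r^q)$ for every $q$.

Since $s$ grows at most linearly, the function $u=e^{-\sqrt{1+|x|^2}}(s-s(t_0,x_0))$ satisfies the hypotheses of Theorem \ref{thm:UC} for every $T\in(t_0,1)$. So $s$ is constant on $[t_0,1)\times\R^d$. Then $\xi=\lim_{t\to1}s(t,X_t)$ is constant, a contradiction.

Thus $\mathcal N$ is null. As $X_t$ has a density for $t>0$, we get $\zeta\ne0$ a.e. The solution is therefore exact, and Proposition \ref{prop:char} applies.
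\end{proof}

\section{Additional proofs}\label{sec:proofs}

\subsection{Proof of Lemma \ref{lem:invariant}}
Lemma \ref{lem:apriori} applies with the vectors \eqref{vectors}, and gives $(Z,\zeta)\in\bmo$. By \eqref{key}, $e^{-Y^i}$ and $\bar Y$ are submartingales. The price $S$ is a martingale under the measure whose density is the stochastic exponential of $-\bar Z\cdot W$. These three facts give the invariance of $\K_R$. \qed

\subsection{Proof of Proposition \ref{prop:char}}
This extends the computation in \cite[Theorem 3.1]{ESX}. Given an exact solution, let $\theta^i=(\bar Z-Z^i)\zeta^+$, where $\zeta^+$ is the pseudoinverse. Then $\bar\theta=0$ and $\theta^i\zeta=(\bar Z-Z^i)P_\zeta$. The process $\nu^i=Z^i+\theta^i\zeta$ is in $\bmo$ and satisfies $\zeta\nu^{i\top}=\zeta\bar Z^\top$.

By \eqref{key} with $c=\theta^i$, the process $\exp(Y^i_0-Y^i-\theta^i\cdot S)$ is the stochastic exponential of $-\nu^i\cdot W$. It is therefore a martingale, and it is the density process of $\Q^i$. Under $\Q^i$, both $S-S_0$ and $\theta^i\cdot S$ are integrals of $\bmo$ processes against a Brownian motion. So they are martingales.

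Conversely, let $G$ be bounded and let $(\theta,S)$ be an equilibrium. Put
\[
L^i_t=\E_t\exp(-(\theta^i\cdot S)_1-E^i),\qquad Y^i=-\log L^i-\theta^i\cdot S .
\]
Jensen's inequality under $\Q^i$ gives $Y^i_t\ge\E^{\Q^i}_t[E^i]$. Market clearing and H\"older's inequality give $e^{-\bar Y_t}\ge\E_te^{-\bar E}$. Together these show that $Y$ is bounded. So is $S=\E^{\Q^i}_\cdot[\xi]$.

Write $\dd L^i=-L^i\nu^i\dd W$. Then $\dd S=\zeta(\nu^{i\top}\dd t+\dd W)$ for every $i$, and $Y^i$ has volatility $Z^i=\nu^i-\theta^i\zeta$. Clearing gives $\bar\nu=\bar Z$, so $\zeta\nu^{i\top}=\zeta\bar Z^\top$ for every $i$. It follows that $\theta^i\zeta=(\bar Z-Z^i)P_\zeta$. The drift of $Y^i$ is $\frac12|Z^i|^2-\frac12|\theta^i\zeta|^2=F^i(Z,P_\zeta)$. \qed

\subsection{Proof of Lemma \ref{lem:correct}}
We keep $Z$ unchanged. First we choose a predictable $P\in\mathcal P(\zeta)$, with $P\in\mathcal P_m(\zeta)$ in the saturated case, such that
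\[
e_t=\int_T^t\big(F(Z,P)-F(Z,\Pi)\big)\dd r
\]
stays small. For any such choice, the integrand is bounded by $C|Z|^2$.

Take $\delta_n>0$ with $\sum\delta_n=\infty$ and $\sum\delta_n^2\le\eps^2/4$. Put $T_0=T$. Let $T_n$ be the first time at which $C\int_{T_{n-1}}^t|Z|^2\dd r=\delta_n$, or $T'$ if that is earlier. Almost surely $T_n=T'$ for large $n$. On $(T_{n-1},T_n]$, choose $P$ to minimize $e_{T_{n-1}}^\top F(Z,P)$. Since $F$ is affine in its second argument and $\Pi$ lies in the convex hull of the admissible projections,
\[
e_{T_{n-1}}^\top(e_t-e_{T_{n-1}})\le0,\qquad\text{and so}\qquad|e_t|^2\le|e_{T_{n-1}}|^2+\delta_n^2 .
\]
Thus $|e|\le\eps/2$. Put $Y'=Y+e$.

Next let $H$ be a predictable $m\times d$ partial isometry with row space the range of $P-P_\zeta$, and with column space orthogonal to that of $\zeta$. It exists because $\rank P\le m$. For every $\beta>0$ we have $P_{\zeta+\beta H}=P$. Let $\Xi=\int_T^\cdot H(\bar Z^\top\dd t+\dd W)$. Put $\beta=2^{-n-1}\eps$ between the $(n-1)$-th and $n$-th unit displacements of $\Xi$. Then $S'=S+\int_T^\cdot\beta\,\dd\Xi$ is within $\eps/2$ of $S$, and $(Y',S')$ is exact. In the saturated case its volatility $\zeta+\beta H$ has rank $m$. \qed

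\subsection{Proof of Theorem \ref{thm:general}}
Part (i) follows from Theorem \ref{thm:BSDE}, applied to \eqref{gen}, and from \eqref{hull}. For (ii), apply Lemma \ref{lem:correct} to this solution on $[0,1]$ and take $G'=(Y'_1,S'_1)$.

For (iv), the generator $-F(z,P_t)$ is continuous in $z$. It satisfies \eqref{AB} with the vectors $\alpha$ and $-e_i$. Solve the BSDE with terminal value $E$, and take $\lambda=\bar Z$. The first half of the proof of Proposition \ref{prop:char} then applies with $\zeta=P$.

It remains to prove (iii). Let $s_m(\zeta)$ be the smallest singular value of $\zeta$. Call a $\K_R$-valued exact solution \emph{regular} if $\int_0^1\beta^2\dd t$ is a bounded random variable, where
\[
\beta=|Z|+|\zeta|+|Z|^2/s_m(\zeta)\qquad(0/0=0).
\]

\emph{Step 1: regular solutions are stable.} Fix a regular solution with terminal value $G$, and write $P=P_\zeta$. Let primes denote any $\K_R$-valued relaxed solution, and let $\delta$ denote differences. We claim that, with $C$ depending on the regular solution but not on the other one,
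\begin{equation}\label{stable}
\sup_t\E\big[|\delta Y_t|^2+|\delta S_t|^2\big]+\E\int_0^1\big(|\delta Z|^2+|\delta\zeta|^2\big)\dd t\le C\,\E|G'-G|^2 .
\end{equation}
Suppose that $\rank\zeta=m$ and $P'\in\mathcal P(\zeta')$. Then $\zeta(\mathrm{Id}-P')=-\delta\zeta(\mathrm{Id}-P')$. As $\rank P'\le m$,
\[
|P-P'|^2\le2(m-\tr PP')=2|P(\mathrm{Id}-P')|^2\le2|\delta\zeta|^2/s_m(\zeta)^2 .
\]
By convexity the same bound holds with $\Pi'$ in place of $P'$. Where $\rank\zeta<m$, regularity forces $Z=0$ a.e. Put $\eta=|\delta Z|+|\delta\zeta|$. The drifts of $\delta Y$ and $\delta S$ are then
\[
F(\delta Z,\Pi')+O(\beta\eta)\qquad\text{and}\qquad\delta\zeta\,\delta\bar Z^\top+O(\beta\eta).
\]
For a small constant $\kappa>0$, put
\[
\Psi=\sum_i\alpha^i\big(e^{-2\delta Y^i}-1+2\delta Y^i\big)+\kappa|\delta S|^2 .
\]
This is comparable to $|\delta Y|^2+|\delta S|^2$. Recall that $F^i(\delta Z,\Pi')\le\frac12|\delta Z^i|^2$ and $\sum_i\alpha^iF^i(\delta Z,\Pi')\ge0$. By It\^o's formula, the drift of $\Psi$ is at least
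\[
c|\delta Z|^2+\kappa|\delta\zeta|^2-C\kappa|\delta\zeta||\delta Z|-C\beta\eta\sqrt\Psi\ \ge\ c'\eta^2-C'\beta^2\Psi .
\]
Multiply $\Psi$ by the bounded process $\exp(C'\int_0^t\beta^2\dd r)$ and take expectations. This proves \eqref{stable}.

\emph{Step 2: regular solutions are plentiful.} Let $\mathfrak m(\zeta)$ be the $\dd t\times\dd\PP$ measure of $\{\rank\zeta<m\}$. We show that, for each $\eps>0$, the terminal values of regular solutions with $\mathfrak m(\zeta)<\eps$ are dense in $\mathcal E_R$.

Shrinking an economy slightly and using (ii), it suffices to approximate the terminal value of a nondegenerate solution with values in $\K_{R'}$, where $R'<R$. Put
\[
Z^k=Z\,1_{\{|Z|\le k,\ s_m(\zeta)\ge1/k\}} .
\]
Run \eqref{sys} forward from $(Y_0,S_0)$ with coefficients $(Z^k,\zeta,P_\zeta)$. Stop when the process reaches $\partial\K_R$ or when $\int|\zeta|^2\dd t$ reaches $k$, and set all coefficients to zero afterwards. The resulting solution is regular. The unstopped processes converge to $(Y,S)$ uniformly in probability. Hence the probability of stopping tends to zero, and the claim follows.

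\emph{Step 3: conclusion.} Use the left side of \eqref{stable} as the squared distance between solutions. Let $O_k$ be the set of economies in $\mathcal E_R$ having a neighbourhood with the following property: the bounded relaxed solutions of all economies in it form a set of diameter less than $1/k$, and each has $\mathfrak m(\zeta)<1/k$.

The set $O_k$ is open. The function $\mathfrak m$ is upper semicontinuous under convergence in measure. So $O_k$ is dense, by Lemma \ref{lem:invariant} and Steps 1 and 2. An economy in $\bigcap_kO_k$ has a bounded relaxed solution by (i). That solution is unique and nondegenerate, hence exact. By Proposition \ref{prop:char}, the economy has exactly one equilibrium, up to null sets. \qed

\section{Future research}\label{sec:future}

The main remaining question is whether every bounded economy has a Radner equilibrium. By Theorem \ref{thm:general} (i), a counterexample must be an economy in which every relaxed solution loses rank on a set of positive measure. The construction of \S\ref{sec:example} shows how small interruptions of trading can sustain one another near such a set. We have not been able to carry it out for general data. Theorem \ref{thm:nonunique} also leaves open whether equilibrium is unique among Markovian price processes.

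\end{document}
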